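\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Slow}{\mathcal{S}}
\newcommand{\Adj}{\mathbf{A}}
\newcommand{\Hyp}{\mathsf{H}}

\title{Sampling in Non-Reconstruction from the Antiferromagnetic Potts and Colourings Models on Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study approximate sampling from the antiferromagnetic $q$-state Potts model on random $\Delta$-regular graphs. Blanca, Galanis, Goldberg, \v{S}tefankovi\v{c}, Vigoda and Yang gave a sampler for the uniqueness regime of the regular tree, and left open whether the weaker property of non-reconstruction suffices. We prove that it does, for all $q\geq 2$, all $\Delta\geq 3$ and all temperatures other than the Kesten--Stigum point. Zero temperature, that is, proper colourings, is included. The algorithm is simulated annealing, and for every fixed $M$ it reaches total variation error $n^{-M}$ in polynomial time.

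Non-reconstruction implies that a product of many mean-zero spin observables, placed at random vertices, relaxes quickly up to a very small error. We pass from $k+1$ factors to $k$ factors by solving a linearised cavity equation, which is possible by Friedman's eigenvalue bound. Descending to $k=0$ shows that every local observable relaxes in polynomial time.
\end{abstract}

\section{Introduction}

For a graph $G=(V,E)$, an integer $q\geq 2$ and a parameter $B\geq 0$, the Potts distribution on assignments $\sigma$ of $q$ colours to $V$ is
\[\mu_G(\sigma)\propto B^{m(\sigma)},\]
where $m(\sigma)$ counts the monochromatic edges. We consider the antiferromagnetic case $B<1$. The case $q=2$ is the Ising model, and $B=0$ gives the uniform distribution on proper colourings.

On a random $\Delta$-regular graph, two phase transitions of the $(\Delta-1)$-ary tree are relevant. In \emph{uniqueness}, no colouring of distant leaves has much influence on the root. In \emph{non-reconstruction}, this is required only of a typical colouring of the leaves. The second regime is much larger. For fixed $q$, uniqueness requires $1-B\leq q/\Delta$, whereas non-reconstruction persists until $1-B$ has order $\Delta^{-1/2}$ \cite{SlyPotts}. For colourings, the two thresholds are at $q=\Delta+1$ and $q\sim\Delta/\log\Delta$ \cite{SlyCol}. The reconstruction threshold is predicted to be the point at which local dynamics on the random graph become glassy \cite{MM}.

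Building on Efthymiou's algorithm for colourings \cite{Efthymiou}, Blanca et al.\ \cite{BGGSVY} gave a sampler with error $O(n^{-\delta})$, for some $\delta>0$, when $q\geq3$, $B\in(0,1)$ is in uniqueness and $B\neq 1-q/\Delta$. Wu, Xu and Yang \cite{WXY} have since shown that this range is exactly $B>1-q/\Delta$. The introduction of \cite{BGGSVY} raises two problems beyond uniqueness. One is to sample the ferromagnetic model, which Galanis and \v{S}tefankovi\v{c} \cite{GS} have now done at all temperatures. The other is to decide whether non-reconstruction suffices for sampling antiferromagnetic models.

The closest work on the second problem is by Galanis and Zhang \cite{GZ}. They sample proper colourings of $G(n,d/n)$ for all sufficiently large $d$ and $q\geq d/\log d$, which matches the non-reconstruction threshold as $d\to\infty$. They also indicate an extension to constraint problems of large arity. At positive temperature, samplers are known in parts of the non-uniqueness regime; see \cite{KLR} for the Ising model, \cite{Schiller} for the Potts model on $G(n,d/n)$, and the discussion in \cite{CWZ}. For approximate \emph{counting} on random regular graphs, Chen, Wang and Zhang \cite{CWZ} reach the replica symmetry breaking threshold by proving zero-freeness; see also \cite{BHLLR}. The usual reduction from sampling to counting is not available there, because it needs partition functions with pinned vertices.

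In this paper we show that non-reconstruction suffices on random regular graphs for every $q\geq2$, every $\Delta\geq3$ and every $B\in[0,1)$ other than the Kesten--Stigum point. No parameter has to be large, and the algorithm works up to the exact threshold, although the value of that threshold is unknown for most $q$ and $\Delta$.

The algorithm is simulated annealing. Its use for sampling without a worst-case mixing bound follows Huang, Mohanty, Rajaraman and Wu \cite{HMRW}; see also \cite{DHMR,HLY} for the Sherrington--Kirkpatrick model. The framework of \cite{HMRW} rests on weak Poincar\'e inequalities. We control only the relaxation of local observables, which is enough for annealing.

\section{Definitions and Main Results}

\subsection{Reconstruction for the Potts model on the tree}

Let $d:=\Delta-1$, and identify the colours with $\Z_q$. For $b\in[0,1]$, set
\begin{equation}\label{eq:w}
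\lambda(b):=-\frac{1-b}{b+q-1},\qquad w_b(i,j):=\frac{q\,b^{\one\{i=j\}}}{b+q-1}=1+\lambda(b)\big(q\one\{i=j\}-1\big).
\end{equation}
Then $b\leq w_b\leq 2$, and $w_b(i,j)\geq1$ for $i\neq j$. On a tree, the Potts distribution with parameter $b$ is a \emph{broadcast}: the root is uniform, and each child of a vertex of colour $i$ independently receives colour $j$ with probability $w_b(i,j)/q$.

Let $T_h$ be the $d$-ary tree of height $h$. Let $X_h$ be the conditional distribution of the colour of its root given the colours of its leaves, in the broadcast with parameter $B$. Thus $X_h$ is a random probability vector.

\begin{definition}
The Potts model with parameter $B$ has \emph{non-reconstruction} on the $d$-ary tree if $X_h\to(1/q,\ldots,1/q)$ in probability as $h\to\infty$.
\end{definition}

By the Kesten--Stigum bound \cite{KS}, non-reconstruction implies $d\lambda(B)^2\leq1$. For $B<1$ this reads
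\[B\geq B_{\KS}:=1-\frac{q}{1+\sqrt{\Delta-1}}.\]

\subsection{Sampling antiferro Potts and colourings on random regular graphs}

Throughout, $n\to\infty$ with $\Delta n$ even.

\begin{theorem}\label{thm:main}
Let $\Delta\geq3$, $q\geq2$, and let $B\in[0,1)$ be in the non-reconstruction regime of the $(\Delta-1)$-ary tree, with $B\neq B_{\KS}$. For every $M>0$ there is a polynomial-time algorithm for which the following holds with probability $1-o(1)$ over a uniformly random $\Delta$-regular graph $G$ with $n$ vertices.

On input $G$, the algorithm outputs an assignment whose distribution $\nu$ satisfies
\[\|\nu-\mu_G\|_{\TV}\leq n^{-M}.\]
For $B=0$, the conclusion includes that $G$ is $q$-colourable. For $B>0$, the algorithm can be taken to be simulated annealing with single-site Glauber dynamics.
\end{theorem}

Uniqueness implies non-reconstruction, and $1-q/\Delta>B_{\KS}$. Theorem~\ref{thm:main} therefore contains the antiferromagnetic theorem of \cite{BGGSVY}. It also covers the point $1-q/\Delta$ excluded there, and gives any inverse-polynomial accuracy.

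Non-reconstruction is known in each of the following three cases, by \cite{BRZ}, \cite{SlyPotts} and \cite{SlyCol} respectively.

\begin{corollary}
The conclusion of Theorem~\ref{thm:main} holds when
\begin{enumerate}
\item $q=2$, $\Delta\geq3$ and $B_{\KS}<B<1$;
\item $q=3$, $\Delta$ is sufficiently large and $B_{\KS}<B<1$;
\item $B=0$ and $3\leq\Delta\leq q(\log q+\log\log q+1-\log2-\epsilon)$, for any $\epsilon>0$ and $q\geq q_0(\epsilon)$.
\end{enumerate}
\end{corollary}

For comparison, the condition $q\geq d/\log d$ of \cite{GZ} corresponds to $d\leq q(\log q+\log\log q+o(1))$.

\begin{remark}
We do not settle the point $B=B_{\KS}$, where non-reconstruction can hold, as it does for $q=2$. The exponent of the running time depends on $q,\Delta,B$ and $M$. We prove no hardness result beyond the reconstruction threshold.
\end{remark}

\section{Proof Approach}

A small change of temperature multiplies the Potts distribution by approximately $1+\delta\bar m$, where $\bar m$ is the centred number of monochromatic edges. Annealing is therefore accurate if the dynamics averages $\bar m$ to almost zero in polynomial time. We call the part of an observable that survives this averaging its \emph{slow part}.

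Call a nontrivial character of the colour of a vertex a \emph{charge}. In non-reconstruction, resampling a tree of logarithmic depth around a charge shrinks it by a factor $n^{-c}$. The constant $c$ is far too small for our purposes. However, a product of $k$ charges at random vertices shrinks by about $n^{-ck}$, so its slow part is negligible when $k$ is large.

The main step is to remove one charge. Let $F_u$ be a product of $k$ charges, one of which is at the vertex $u$. For the appropriate eigenvalue $\kappa$ of the interaction, consider
\[(1+d\kappa^2)F_u-\kappa\sum_{v\sim u}F_v.\]
If we delete the edges at $u$ and average over its colour, then all terms with $k$ charges cancel, and the remaining terms have at least $k+1$. The matrix $(1+d\kappa^2)I-\kappa\Adj$, where $\Adj$ is the adjacency matrix, is a multiple of the Bethe Hessian \cite{SKZ}. For $B>B_{\KS}$ it has a bounded inverse, by Friedman's theorem \cite{Friedman}. So the slow parts with $k$ charges are controlled by those with $k+1$ charges. The calculation fails only for a fraction $O(1/n)$ of the vertices $u$, and these are handled by induction on the accuracy. This scheme is related to the high-temperature cavity method \cite{Talagrand} and to correlation equations of Kirkwood--Salsburg type, here applied to the dynamics.

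Two difficulties remain. First, deleting an edge changes the means of observables. We avoid recentring by using two independent copies of the model, as in the duplicate-variable method \cite{Ginibre}. A function that changes sign when the copies are exchanged has mean zero on \emph{every} graph.

Second, near $B=0$, deleting an edge changes the distribution by an unbounded factor. We show that, with overwhelming probability, a local resampling satisfies the deleted edge with probability $n^{-o(1)}$. The induction can afford this loss.

\subsection{Organisation}
Section~\ref{sec:graphs} collects the properties of random graphs that we need. Section~\ref{sec:alg} gives the algorithm and proves Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:energy}. Section~\ref{sec:slow} proves that lemma by the induction described above. Sections~\ref{sec:trees} and~\ref{sec:Z} contain the deferred estimates for trees and for the partition function.

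\section{Properties of random regular graphs}\label{sec:graphs}

Fix $q,\Delta,B$ as in Theorem~\ref{thm:main}, and assume that $M$ is a positive integer. We have $d\lambda(B)^2<1$, so $B=0$ forces $q\geq3$. Let $b_*:=B$ if $B>0$, and $b_*:=n^{-M-3}$ if $B=0$. Set
\[J:=n^{M+4},\qquad b_j:=b_*^{\,j/J}\quad(0\leq j\leq J),\qquad r:=\lfloor10^{-3}\log_\Delta n\rfloor,\qquad C_0:=M+q+7.\]
Unless stated otherwise, estimates are uniform in $b\in[b_*,1]$, and we often omit $b$ from the notation.

We use the configuration model, in which each vertex of $V=[n]$ has $\Delta$ \emph{points}. A \emph{graph} $H$ is a matching of the points, not necessarily perfect. Loops and double edges count as cycles. We write
\[Z_{H,b}:=\sum_\sigma\prod_{uv\in H}w_b(\sigma_u,\sigma_v),\]
and $\mu_H=\mu_{H,b}$ for the corresponding Potts distribution.

A \emph{pattern} is a set $P$ of points whose size is even and bounded independently of $n$. Let $V(P)$ be the set of vertices that have a point in $P$, and let $H_P$ be a uniformly random perfect matching of the points outside $P$. The graph $H_\emptyset$ is simple with probability bounded away from zero, and is then a uniformly random $\Delta$-regular graph \cite[Chapter 9]{JLR}.

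\begin{lemma}\label{lem:complete}
Let $b\in[0,1]$. Suppose that a set $E_1$ of edges of $H_P$ has been revealed, and that the remaining edges form a uniform matching of the remaining points. For every function $f\geq0$ determined by the revealed edges,
\[\E\Big[\sum_\sigma f(\sigma)\prod_{uv\in H_P}w_b(\sigma_u,\sigma_v)\,\Big|\,E_1\Big]\leq(\Delta n+1)^q\sum_\sigma f(\sigma)\prod_{uv\in E_1}w_b(\sigma_u,\sigma_v).\]
\end{lemma}
\begin{proof}
Fix $\sigma$, and let $\rho$ be the empirical colour distribution of the $N$ remaining points. If these points were coloured independently from $\rho$, a uniform matching would have expected weight $(1+\lambda(b)(q\sum_i\rho_i^2-1))^{N/2}\leq1$. The most likely empirical distribution in this experiment is $\rho$, so it has probability at least $(N+1)^{-q}$. Conditioning on it shows that the expected weight under $\sigma$ is at most $(N+1)^q$.
\end{proof}

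The next lemma is proved in Section~\ref{sec:Z}.

\begin{lemma}\label{lem:Z}
With probability $1-o(1)$, a random $\Delta$-regular graph $G$ satisfies $Z_{G,b_j}\geq q^nn^{-C_0}$ for all $0\leq j\leq J$.
\end{lemma}

Our argument repeatedly changes a few edges, so we need a class of graphs that tolerates such changes.

\begin{definition}
Let $\epsilon_0:=(1-\sqrt d\,|\lambda(B)|)^2/4$. A \emph{reference graph} at $b$ is a perfect matching $G_0$ of the points such that
\begin{enumerate}
\item its adjacency matrix has no eigenvalue below $-2\sqrt d-\epsilon_0$;
\item at most $n^{1/10}$ vertices lie on cycles of length at most $30r$;
\item $Z_{G_0,b}\geq q^nn^{-C_0}$.
\end{enumerate}
A graph $H$ is \emph{$s$-good} at $b$ if it has no loops, every ball of radius $r+2$ induces at most one cycle, and $|H\triangle G_0|\leq s$ for some reference graph $G_0$.
\end{definition}

Goodness is invariant under relabelling. Deleting an edge from an $s$-good graph gives an $(s+1)$-good graph.

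\begin{lemma}\label{lem:good}
With probability $1-o(1)$, a random $\Delta$-regular graph is $0$-good at every $b_j$.
\end{lemma}
\begin{proof}
Friedman's theorem \cite{Friedman} states that, for each fixed $\epsilon>0$, with probability $1-o(1)$ all eigenvalues but the largest have modulus at most $2\sqrt d+\epsilon$. This gives Item~1. The expected number of vertices on cycles of length at most $30r$ is $O(d^{30r})=O(n^{0.03})$, which gives Item~2. Item~3 is Lemma~\ref{lem:Z}. Finally, exploring a ball of radius $r+2$ reveals at most $n^{0.01}$ edges, each of which closes a cycle with conditional probability at most $n^{-0.98}$. Two such edges occur with probability $o(1/n)$, and we take a union bound over the centres.
\end{proof}

\begin{lemma}\label{lem:spectral}
There is $c_0>0$ such that for every $s$ there is $\ell\geq2$ with the following property. If $H$ is $s$-good and $H[U]$ has no cycle of length at most $\ell$, then
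\[(1+d\kappa^2)I-\kappa\Adj_{H[U]}\succeq c_0I\qquad\mbox{for }\kappa\in\{\lambda(b),\lambda(b)^2\}.\]
\end{lemma}
\begin{proof}
For $\kappa=\lambda(b)^2$, the least eigenvalue is at least $1+d\kappa^2-\Delta\kappa=(1-\kappa)(1-d\kappa)$, which is at least $(1-d\lambda(B)^2)^2$. For $\kappa=\lambda(b)\leq0$, it suffices to prove $\Adj_{H[U]}\succeq-(2\sqrt d+2\epsilon_0)I$, because
\[1+d\kappa^2-|\kappa|(2\sqrt d+2\epsilon_0)\geq(1-\sqrt d\,|\kappa|)^2-2\epsilon_0\geq2\epsilon_0.\]

We use the standard IMS localisation argument. Let $S$ be the set of endpoints of edges of $H\triangle G_0$. Choose an integer $R$ with $\Delta\pi^2/(8R^2)\leq\epsilon_0$, and put $\theta_v:=\frac{\pi}{2R}\min\{R,\mathrm{dist}_H(v,S)\}$. For a real vector $f$ supported on $U$, let $f_1:=f\cos\theta$ and $f_2:=f\sin\theta$. Then $|f_1|^2+|f_2|^2=|f|^2$, and
\[\big|f^\top\Adj_Hf-f_1^\top\Adj_Hf_1-f_2^\top\Adj_Hf_2\big|=\Big|\sum_{u,v}(\Adj_H)_{uv}f(u)f(v)\big(1-\cos(\theta_u-\theta_v)\big)\Big|\leq\epsilon_0|f|^2.\]
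The vector $f_2$ vanishes on $S$, so $f_2^\top\Adj_Hf_2=f_2^\top\Adj_{G_0}f_2\geq-(2\sqrt d+\epsilon_0)|f_2|^2$. The support of $f_1$ has at most $\ell:=2+2s\Delta^R$ vertices, so it induces a forest. A forest of maximum degree at most $\Delta$ has spectral radius at most $2\sqrt d$. Adding the bounds completes the proof.
\end{proof}

The last lemma of this section deals with hard constraints. It is proved in Section~\ref{sec:flex}.

\begin{lemma}\label{lem:flex}
There are $\tau=n^{-o(1)}\leq1$ and $\zeta=n^{-\omega(1)}$ for which the following holds. Call an edge $e=uv$ of $H$ \emph{flexible} if there is a set $\Lambda$, contained in a ball of radius $r$ of $H-e$, such that
\[\mu_{H-e}\big(w(\sigma_u,\sigma_v)\mid\sigma_{V\setminus\Lambda}\big)\geq\tau\quad\mbox{with $\mu_{H-e}$-probability at least }1-\zeta.\]
Fix $s$ and a pattern $P$. Outside an event of probability $n^{-\omega(1)}$, if $H_P$ is $s$-good, then all edges are flexible in every graph obtained from $H_P$ by deleting at most $s$ edges.
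\end{lemma}

For a flexible edge we have
\begin{equation}\label{eq:ratio}
Z_H/Z_{H-e}=\mu_{H-e}\big(w(\sigma_u,\sigma_v)\big)\geq\tau/2.
\end{equation}
An $s$-good graph $H$ is obtained from $G_0$ by first deleting the edges of $G_0\setminus H$ and then adding those of $H\setminus G_0$. Each deletion reduces $Z$ by a factor of at most $2$, and \eqref{eq:ratio} applies to each addition. Hence, outside an event of probability $n^{-\omega(1)}$,
\begin{equation}\label{eq:ZH}
H_P\mbox{ is $s$-good}\quad\Longrightarrow\quad Z_{H_P}\geq q^nn^{-C_0-1}.
\end{equation}
It will matter that this exponent does not depend on $s$ or $P$.

\section{Algorithm for the antiferromagnetic Potts model}\label{sec:alg}

\subsection{The algorithm}

One step of the \emph{block dynamics} $K_b$ picks a uniformly random vertex and resamples the ball of radius $r$ around it from $\mu_{G,b}$, conditioned on the other colours. If the ball has at most one cycle, dynamic programming does this in polynomial time. The algorithm is given in Figure~\ref{fig:alg}. Polynomially many bits of precision make its rounding errors exponentially small, and we ignore them.

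\begin{figure}[h]
\begin{mdframed}
\textbf{Algorithm} \textsc{Anneal}$(G)$

\smallskip
\noindent\textbf{parameters:} $q,B,M$, and a sufficiently large integer $C$

\smallskip
\noindent\textbf{if} some ball of radius $r$ contains more than one cycle \textbf{then return} \textsc{Fail}

\noindent Choose $\sigma\in\Z_q^V$ uniformly at random.

\noindent\textbf{for} $j=1$ \textbf{to} $J$: update $\sigma$ by $n^{C+1}$ steps of $K_{b_j}$.

\noindent\textbf{return} $\sigma$.
\end{mdframed}
\caption{\label{fig:alg}Simulated annealing from $b_0=1$ to $b_J=b_*$.}
\end{figure}

\subsection{The slow part of an observable}

Let $\Gamma:=\Z_q^2$ and $\pi_H:=\mu_H\otimes\mu_H$. We regard a pair of colourings as a configuration $\omega=(\sigma,\sigma')\in\Gamma^V$, and call $\omega_v$ the \emph{spin} of $v$. Let $\chi_a$, for $a\in\Gamma$, be the characters of $\Gamma$. By \eqref{eq:w}, the weight of an edge $e=uv$ in the doubled system is
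\begin{equation}\label{eq:fourier}
w_e(\omega):=w(\sigma_u,\sigma_v)\,w(\sigma'_u,\sigma'_v)=\sum_{a\in\Gamma}\lambda_a\,\chi_a(\omega_u)\chi_{-a}(\omega_v),\qquad\lambda_a:=\lambda(b)^{|a|},
\end{equation}
where $|a|$ is the number of nonzero coordinates of $a$ and $\lambda_0=1$.

We work in the complex space $L^2(\pi_H)$. Let $\Pi_\Lambda$ be conditional expectation given the spins outside $\Lambda$, and let $\Lambda_v$ be the ball of radius $r$ around $v$ in $H$. Define
\[L_H:=\sum_v(I-\Pi_{\Lambda_v}),\qquad\Dir_H(\Phi):=\langle\Phi,L_H\Phi\rangle=\sum_v\|\Phi-\Pi_{\Lambda_v}\Phi\|^2.\]
Suppose that $\Lambda$ is a union of $j$ disjoint, mutually non-adjacent sets, each contained in a ball of radius $r$. The corresponding projections commute and have product $\Pi_\Lambda$, so
\begin{equation}\label{eq:blocks}
\|\Phi-\Pi_\Lambda\Phi\|^2\leq j\,\Dir_H(\Phi).
\end{equation}

\begin{definition}
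A function $\Phi$ is \emph{antisymmetric} if $\Phi(\sigma,\sigma')=-\Phi(\sigma',\sigma)$. For $t\geq1$, let
\[\Slow_{H,t}(F):=\sup\big\{|\langle\Phi,F\rangle|:\ \Phi\mbox{ antisymmetric},\ \|\Phi\|^2+t\,\Dir_H(\Phi)\leq1\big\}.\]
\end{definition}

Write $F^\circ$ for the antisymmetric part of $F$. Since $L_H$ commutes with the exchange of the two copies,
\[\Slow_{H,t}(F)^2=\langle F^\circ,(I+tL_H)^{-1}F^\circ\rangle.\]
Thus $\Slow_{H,t}$ is a Hilbert seminorm. It is nonincreasing in $t$, is at most the $L^2$ norm, and vanishes on constants. For $\Lambda$ as in \eqref{eq:blocks},
\begin{equation}\label{eq:fast}
\Slow_{H,t}(F-\Pi_\Lambda F)\leq\sqrt{j/t}\,\|F\|_\infty.
\end{equation}

The next lemma compares these seminorms when an edge is deleted or added.

\begin{lemma}\label{lem:compare}
Let $H'=H-e$, $\|F\|_\infty=O(1)$, $t\geq1$ and $t^+:=n^{2M+8}t$.
\begin{enumerate}
\item[(a)] If $e$ is flexible in $H$, then $\Slow_{H,t^+}(F)\leq n^{o(1)}\Slow_{H',t}(Fw_e)+n^{-\omega(1)}$.
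\item[(b)] If the endpoints of $e$ are at distance greater than $4r$ in $H'$, then $\Slow_{H',t^+}(Fw_e)\leq6\,\Slow_{H,t}(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\pi_H=\pi_{H'}w_e/z$, where $z:=\pi_{H'}(w_e)\leq4$. Hence
\[z\langle\Phi,F\rangle_H=\langle\Phi,Fw_e\rangle_{H'}.\]
The two measures are within a factor $R:=4/b_*^2$ of each other. So are the two values of $\|\Phi-\Pi_\Lambda\Phi\|^2$, since this quantity is the squared distance from $\Phi$ to the functions of $\omega_{V\setminus\Lambda}$.

(a) Let $\Phi$ be admissible in the definition of $\Slow_{H,t^+}$. In this part, unmarked norms and projections refer to $H'$. Balls of $H'$ are contained in the corresponding balls of $H$, so $t\Dir_{H'}(\Phi)\leq tR\,\Dir_H(\Phi)\leq1$. Also $\|\Phi\|^2\leq R$.

Put $S:=\Slow_{H',t}(Fw_e)$ and $g:=(I+tL_{H'})^{-1}(Fw_e)^\circ$. Then $\|g\|^2+t\Dir_{H'}(g)=S^2$. The resolvent is a Markov operator, so $\|g\|_\infty=O(1)$. By Cauchy--Schwarz,
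\[|\langle\Phi,Fw_e\rangle|=|\langle\Phi,g\rangle+t\langle\Phi,L_{H'}g\rangle|\leq|\langle\Phi,g\rangle|+S.\]
Let $\Lambda$ witness the flexibility of $e$, and let $\mathcal D$ be the event $\Pi_\Lambda w_e\geq\tau^2$. Then $\pi_{H'}(\mathcal D)\geq1-2\zeta$, and in particular $z\geq\tau^2/2$. The function $\Psi:=\Pi_\Lambda\Phi$ satisfies $\|\Phi-\Psi\|\leq1$ by \eqref{eq:blocks}, and
\[\tau^2\|\Psi\one_{\mathcal D}\|^2\leq\pi_{H'}(|\Psi|^2w_e)\leq2z\|\Phi\|_H^2+8\|\Phi-\Psi\|^2\leq16.\]
Hence $\|\Phi\one_{\mathcal D}\|\leq1+4/\tau$. Splitting according to $\mathcal D$ gives
\[|\langle\Phi,g\rangle|\leq(1+4/\tau)S+O(\sqrt{R\zeta}).\]
Dividing by $z$ proves (a).

(b) Let $\Phi$ be admissible for $\Slow_{H',t^+}$. Each ball of radius $r$ in $H$ is contained in a union of at most two disjoint, non-adjacent balls of radius $r$ in $H'$. The second ball, if needed, is centred at the far endpoint of $e$. By \eqref{eq:blocks}, $t\Dir_H(\Phi)\leq2nRt\,\Dir_{H'}(\Phi)\leq1$. Also $\|\Phi\|_H^2\leq4/z$. Therefore
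\[|\langle\Phi,Fw_e\rangle_{H'}|\leq z\sqrt{1+4/z}\;\Slow_{H,t}(F)\leq6\,\Slow_{H,t}(F).\qedhere\]
\end{proof}

We view $m=m(\sigma)$ as a function of the first copy. The following estimate, proved in Section~\ref{sec:slow}, is the main ingredient in the analysis.

\begin{lemma}\label{lem:energy}
For every $\alpha>0$ there is an integer $C$ such that, for all large $n$ and all $b\in[b_*,1]$, the graph $G=H_\emptyset$ satisfies
\[\E\big[\one\{G\mbox{ is $0$-good}\}\,\Slow_{G,n^C}(m)^2\big]\leq n^{-\alpha}.\]
\end{lemma}

\subsection{Combining the pieces: proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C$ from Lemma~\ref{lem:energy} with $\alpha=3M+7$, and put $t:=n^C$. We use Lemmas~\ref{lem:good}, \ref{lem:flex} and~\ref{lem:energy}, Markov's inequality and a union bound over $j$. They show that, with probability $1-o(1)$, at every $b_j$ the graph $G$ is $0$-good, has only flexible edges, and satisfies $\Slow_{G,t}(m)\leq n^{-M-1}$. Fix such a graph.

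Write $\mu_j:=\mu_{G,b_j}$, $\bar m:=m-\mu_j(m)$ and $K_{b_j}=I-L/n$. The operator $K_{b_j}$ is an average of orthogonal projections in $L^2(\mu_j)$, so $L$ has spectrum in $[0,n]$. On this interval $(1-x/n)^{2nt}\leq(1+tx)^{-1}$. Hence
\begin{equation}\label{eq:relax}
\|K_{b_j}^{nt}\bar m\|^2\leq\langle\bar m,(I+tL)^{-1}\bar m\rangle\leq2\,\Slow_{G,t}(m)^2.
\end{equation}
The second inequality follows by taking $\Phi=(\phi(\sigma)-\phi(\sigma'))/\sqrt2$, with $\mu_j(\phi)=0$, in the definition of $\Slow$.

Let $\delta:=J^{-1}\log(1/b_*)$. Uniformly in $\sigma$,
\[\frac{\mu_{j-1}}{\mu_j}=\frac{e^{\delta m}}{\mu_j(e^{\delta m})}=1+\delta\bar m+O(\delta^2n^2).\]
By reversibility and \eqref{eq:relax},
\[\|\mu_{j-1}K_{b_j}^{nt}-\mu_j\|_{\TV}=O(\delta n^{-M-1}+\delta^2n^2).\]
The algorithm starts from $\mu_0$, and Markov kernels do not increase total variation distance. Summing over $j$ gives $\|\nu-\mu_J\|_{\TV}=o(n^{-M})$.

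If $B>0$, then $\mu_J=\mu_G$. If $B=0$, then \eqref{eq:ratio} shows that each edge is monochromatic under $\mu_J$ with probability at most $4b_*/\tau$. So $\mu_J$ gives probability $1-o(n^{-M})$ to proper colourings, and it gives all of them the same weight. This proves the error bound in both cases.

It remains to replace blocks by single sites when $B>0$; the argument is standard, cf.\ \cite{BKMP}. On a tree with arbitrary external fields, deleting the edges at the root changes variances and single-site Dirichlet forms by bounded factors, and leaves a product measure. By tensorisation and induction, the Poincar\'e constant at height $h$ is $e^{O(h)}$. One extra edge costs another bounded factor. Since $r=O(\log n)$, we obtain $L\preceq n^{O(1)}L'$, where $L'$ is the single-site analogue of $L$. So the bound \eqref{eq:relax} on $\|K_{b_j}^{nt}\bar m\|$ also holds for Glauber dynamics run for polynomially many more steps.
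\end{proof}

\section{Analysing the slow part of local observables}\label{sec:slow}

In this section we prove Lemma~\ref{lem:energy}. All functions have supremum norm $O(1)$. Constants may depend on the bounds for $|P|$ and $\|F\|_\infty$, but not otherwise on $P$, $F$ or $b$.

\begin{definition}
A function $F$ is \emph{$\alpha$-small on $P$} if for all $s$ and $\eta>0$ there is $C$ such that, for all large $n$,
\[\E\big[\one\{H_P\mbox{ is $s$-good}\}\,\Slow_{H_P,n^C}(F)^2\big]\leq n^{-\alpha+\eta}.\]
A function $F$ of the spins on $V(P)$ has \emph{$k$ charges} if $F=F'\prod_{i=1}^k\chi_{a_i}(\omega_{x_i})$, where all $a_i\neq0$, the $x_i$ are distinct vertices with exactly one point in $P$, and $F'$ does not depend on their spins.

Let $\Hyp(\alpha,k)$ be the statement that, on every pattern, every function with $k$ charges is $\alpha$-small.
\end{definition}

A function with more than $k$ charges also has $k$ charges, and every function of the spins on $V(P)$ has $0$ charges. A bounded linear combination of boundedly many $\alpha$-small functions is $\alpha$-small. We use two further rules.

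\medskip\noindent\textbf{Cutting.} Let $E_1$ be a fixed set of $O(1)$ disjoint pairs of points outside $P$, and let $P'$ be $P$ together with these points. If $F\prod_{e\in E_1}w_e$ is $\alpha$-small on $P'$, then $F$ is $\alpha$-small on $P$ with the expectation conditioned on $E_1\subseteq H_P$.

Indeed, under this conditioning $H_P-E_1$ is distributed as $H_{P'}$, and we apply Lemma~\ref{lem:compare}(a) once for each edge. This increases $s$ and $C$ by constants. The exceptional event of Lemma~\ref{lem:flex} still has probability $n^{-\omega(1)}$, because the event $E_1\subseteq H_P$ has probability $n^{-O(1)}$.

\medskip\noindent\textbf{Averaging.} If all the points of $u$ lie in $P$, then $u$ is isolated in $H_P$. By \eqref{eq:fast}, $F$ is then $\alpha$-small whenever its uniform average over $\omega_u$ is.

\subsection{Observables with many charges}

The following tree estimate is proved in Section~\ref{sec:treeproof}.

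\begin{lemma}\label{lem:tree}
Let $b\in[B,1]$, and let $T$ be a subtree of $T_h$ containing the root. In the broadcast on $T$ with parameter $b$, let $X$ be the conditional distribution of the root colour given the colours at depth $h$. The following bounds hold with constants independent of $b$, $T$ and $h$.
\begin{enumerate}
\item[(a)] For some $\theta<1$, every nontrivial character $\chi$ of $\Z_q$ satisfies $\E|\sum_cX(c)\chi(c)|^2=O(\theta^h)$.
\item[(b)] If $B=0$, then for every $\alpha>0$ there are $C_\alpha$ and $h_\alpha$ such that $\Pr(\max_cX(c)\geq1-\xi)\leq C_\alpha\xi^\alpha$ whenever $h\geq h_\alpha$ and $\xi\geq3^{-(3/2)^{h-h_\alpha}}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:many}
For every $\alpha$ there is $k$ such that $\Hyp(\alpha,k)$ holds.
\end{lemma}
\begin{proof}
Let $F$ have $k=8j$ charges, and assume $|F|\leq1$. After exchanging the copies if necessary, we can select $4j$ charges for which the first coordinate of $a_i$ is nonzero. From each of their vertices in turn, grow a breadth-first tree of depth $r$ in $H=H_P$. Call a revealed edge a \emph{collision} if it leads to $V(P)$ or to a vertex seen earlier, and do not continue along such edges. At most $n^{0.01}$ edges are revealed, and each is a collision with conditional probability at most $n^{-0.98}$. So the probability of $j$ or more collisions is at most $n^{-j/2}$.

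Suppose that there are fewer than $j$ collisions. Each touches at most two trees, so we can choose $2j$ untouched trees. These are disjoint copies of $T_r$ that meet $V(P)$ only in their roots. Let $\Lambda$ be the set of their non-leaf vertices. Given the spins outside $\Lambda$, the trees are independent, and so are the two copies. Hence
\[|\Pi_\Lambda F|^2\leq\prod_{i=1}^{2j}\beta_i(\sigma),\]
where $\beta_i$ is the squared modulus in Lemma~\ref{lem:tree}(a), evaluated at the leaves of the $i$th tree in the first copy.

Apply Lemma~\ref{lem:complete}, bounding the weight of each collision by $2$. The other revealed edges form a forest, on which the weights describe independent broadcasts. Thus
\[\E\Big[Z_H\,\mu_H\Big(\prod_i\beta_i\Big)\,\Big|\,\mbox{revealed edges}\Big]=O(n^qq^n\theta^{2jr}).\]
Together with \eqref{eq:ZH} and \eqref{eq:fast}, this gives
\[\E\big[\one\{H\mbox{ is $s$-good}\}\,\Slow_{H,n^C}(F)^2\big]=O\big(n^{-j/2}+n^{C_0+q+1}\theta^{2jr}+n^{-C}\big).\]
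Since $\theta^r=n^{-\Omega(1)}$, it suffices to take $j$ and $C$ large.
\end{proof}

\subsection{Removing one charge}

We first treat a charge placed at a vertex of full degree.

\begin{lemma}\label{lem:solve}
Let $k\geq1$, and assume $\Hyp(\alpha,0)$ and $\Hyp(\alpha+1,k+1)$. Let $F'$ have $k-1$ charges on a pattern $Q$, let $a\neq0$, and put $F_u:=F'\chi_a(\omega_u)$. Then $F_x$ is $(\alpha+1)$-small on $Q$ for every $x\notin V(Q)$.
\end{lemma}
\begin{proof}
Fix $s$, and take $\ell$ from Lemma~\ref{lem:spectral}. Write $H=H_Q$, $\kappa=\lambda_a$ and $\Slow=\Slow_{H,n^C}$, with $C$ sufficiently large. Let $W$ consist of $V(Q)$ and all vertices on cycles of length at most $\ell$. Define
\[R_u:=(1+d\kappa^2)F_u-\kappa\sum_{v\sim u}F_v.\]
If $H$ is $s$-good, the matrix of Lemma~\ref{lem:spectral}, with $U=V\setminus W$, has an inverse of norm at most $1/c_0$. The same norm bound holds when the matrix acts on vectors with entries in a Hilbert space. We apply it to $(F_u)_{u\in U}$, with the seminorm $\Slow$. The row of $u$ gives $R_u$ unless $u$ has a neighbour in $W$. Therefore
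\begin{equation}\label{eq:solve}
\sum_{u\in V}\Slow(F_u)^2\leq O(1)\sum_{u:\,\mathrm{dist}(u,W)\geq2}\Slow(R_u)^2+O(1)\sum_{v:\,\mathrm{dist}(v,W)\leq2}\Slow(F_v)^2.
\end{equation}
We bound the expectation of each sum on the event that $H$ is $s$-good.

A vertex $v$ in the last sum either belongs to $V(Q)$ or lies on an edge set $E_1$ of one of two kinds: a path of length at most $2$ from $V(Q)$, or a cycle of length at most $\ell$ with a path of length at most $2$ attached. The expected number of such sets in $H$ is $O(1)$. Conditioned on the presence of any one of them, $F_v$ is $\alpha$-small, by cutting $E_1$ and using $\Hyp(\alpha,0)$. For $v\in V(Q)$ we use $\Hyp(\alpha,0)$ directly. So the last sum contributes $O(n^{-\alpha+\eta})$.

A vertex $u$ in the first sum on the right has $\Delta$ distinct neighbours $v_1,\ldots,v_\Delta$, and none of $u,v_1,\ldots,v_\Delta$ is in $V(Q)$. Condition on the edges at $u$, cut them, and average over $\omega_u$. By \eqref{eq:fourier}, this replaces $R_u$ by $F'g$, where
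\[g:=(1+d\kappa^2)g_a-\kappa\,g_0\sum_{i=1}^\Delta\chi_a(\omega_{v_i}),\qquad g_c:=\sum_{c_1+\cdots+c_\Delta=c}\ \prod_{i=1}^\Delta\lambda_{c_i}\chi_{c_i}(\omega_{v_i}).\]
In each Fourier term of $g$ the indices sum to $a$, so $g$ has no constant term.

Consider the terms that involve exactly one vertex. In $g_a$ they sum to $\kappa\sum_i\chi_a(\omega_{v_i})$. In $g_0\chi_a(\omega_{v_i})$ they sum to $\chi_a(\omega_{v_i})+\kappa^2\sum_{j\neq i}\chi_a(\omega_{v_j})$. Summing the latter over $i$ gives $(1+d\kappa^2)\sum_i\chi_a(\omega_{v_i})$. These terms therefore cancel in $g$.

It follows that $F'g$ is a bounded combination of functions with at least $(k-1)+2$ charges. By $\Hyp(\alpha+1,k+1)$, this sum contributes $n\cdot O(n^{-\alpha-1+\eta})$.

So the left side of \eqref{eq:solve} has expectation $O(n^{-\alpha+\eta})$ on the good event. By symmetry, all $n-O(1)$ vertices outside $V(Q)$ contribute equally, which proves the lemma.
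\end{proof}

\begin{lemma}\label{lem:step}
For every $k\geq0$, the statements $\Hyp(\alpha,0)$ and $\Hyp(\alpha+1,k+1)$ imply $\Hyp(\alpha+1,k)$.
\end{lemma}
\begin{proof}
Let $F$ have $k$ charges on $P$.

\medskip\noindent\textbf{Case I: $k=0$.} Condition on the edges of $H_P$ that meet $V(P)$, and cut them. With probability $1-O(1/n)$, they lead to distinct vertices outside $V(P)$. The other outcomes contribute $O(n^{-1-\alpha+\eta})$, by $\Hyp(\alpha,0)$. For a typical outcome, average over the spins of $V(P)$, whose vertices are now isolated, and expand the result in characters of the spins at the new vertices. The constant term has seminorm zero. Every other term has a charge, so $\Hyp(\alpha+1,1)$ applies.

\medskip\noindent\textbf{Case II: $k\geq1$.} Write $F=F'\chi_a(\omega_x)$, where $F'$ has $k-1$ charges and does not depend on $\omega_x$. Let $p_x$ be the point of $x$ in $P$, and put $\kappa:=\lambda_a$ and $F_u:=F'\chi_a(\omega_u)$. We restore the degree of $x$ by a switching.

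Fix $s$, and let $H=H_P$. Call a vertex \emph{remote} if its ball of radius $10r$ induces a tree and avoids $V(P)$. If $H$ is $s$-good, then all but $o(n)$ vertices are remote. Indeed, any other vertex is within distance $10r$ of $V(P)$, of an edge of $H\triangle G_0$, or of a cycle of $G_0$ of length at most $30r$.

Choose a uniformly random matched point $p_y$, with partner $p_z$, and let $y,z$ be their vertices. Let $\mathcal G$ be the event that $H$ is $s$-good and $y$ is remote. Restricting the expectation that we must bound to $\mathcal G$ loses at most a factor $2$. By symmetry, we may then fix $p_y,p_z$ at distinct vertices outside $V(P)$, and condition on $e:=\{p_y,p_z\}\in H$. Define
\[H_1:=H-e,\qquad e':=\{p_x,p_y\},\qquad H_2:=H_1+e'.\]
The graph $H_1$ is distributed as $H_{P_1}$, where $P_1:=P\cup\{p_y,p_z\}$. By Lemmas~\ref{lem:flex} and~\ref{lem:compare}(a), it suffices to bound $\E[\one_{\mathcal G}\,\Slow_{H_1,n^C}(Fw_e)^2]$.

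By \eqref{eq:fourier}, $Fw_e-F$ is a combination of functions with $k+2$ charges on $P_1$. Also, $F_xw_{e'}=F_x+\kappa F_y$ and $F_yw_{e'}=F_y+\kappa F_x$, up to terms with charges at both $x$ and $y$. Hence
\[Fw_e=\frac{(F_x-\kappa F_y)\,w_{e'}}{1-\kappa^2}+\widetilde F,\]
where $\widetilde F$ is a bounded combination of functions with $k+1$ charges on $P_1$. By assumption, $\widetilde F$ is $(\alpha+1)$-small.

On $\mathcal G$, the vertices $x$ and $y$ are at distance greater than $10r$ in $H_1$. Moreover, $H_2$ is $(s+2)$-good. To see this, note that a ball of radius $r+2$ containing $e'$ consists of part of such a ball of $H_1$ and an acyclic part near $y$, joined only by $e'$. By Lemma~\ref{lem:compare}(b), it remains to bound
\begin{equation}\label{eq:last}
\E\big[\one\{H_2\mbox{ is $(s+2)$-good}\}\,\Slow_{H_2,n^C}(F_u)^2\big]\qquad\mbox{for }u\in\{x,y\}.
\end{equation}

Let $Q:=(P\setminus\{p_x\})\cup\{p_z\}$. Then $x,y\notin V(Q)$, the function $F'$ has $k-1$ charges on $Q$, and $H_2$ is distributed as $H_Q$ conditioned on containing $e'$. In $H_Q$, the partner of $p_u$ is at a vertex outside $V(Q)\cup\{u\}$ with probability $1-O(1/n)$, and all such partners give the same conditional expectation. So \eqref{eq:last} is at most twice the unconditioned expectation for $H_Q$. Lemma~\ref{lem:solve} bounds this by $n^{-\alpha-1+\eta}$.
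\end{proof}

\subsection{Proof of Lemma~\ref{lem:energy}}

\begin{proof}
The statement $\Hyp(0,0)$ holds because $\Slow(F)\leq\|F\|_\infty$. Suppose that $\Hyp(\alpha,0)$ holds. Lemma~\ref{lem:many} gives $\Hyp(\alpha+1,k)$ for some $k$, and $k$ applications of Lemma~\ref{lem:step} give $\Hyp(\alpha+1,0)$. Hence $\Hyp(\alpha,0)$ holds for every $\alpha$.

Condition on a given pair of points forming an edge $uv$ of $G$. By cutting, $\one\{\sigma_u=\sigma_v\}$ is then $\alpha$-small for every $\alpha$. The lemma follows from
\[\Slow(m)^2\leq\frac{\Delta n}{2}\sum_{uv\in G}\Slow(\one\{\sigma_u=\sigma_v\})^2.\qedhere\]
\end{proof}

\section{Analysing the Potts model on tree-like neighbourhoods}\label{sec:trees}

\subsection{Proof of Lemma~\ref{lem:tree}}\label{sec:treeproof}

Part (a) follows from the usual expansion of the tree recursion, cf.\ \cite{SlyPotts}. Part (b) is related to the doubly exponential decay of freezing used by Sly and Zhang \cite{SZ}.

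\begin{proof}
We first reduce to $T=T_h$ and $b=B$. With $\gamma:=\lambda(b)/\lambda(B)\in[0,1]$, we have
\begin{equation}\label{eq:perc}
w_b=\gamma w_B+(1-\gamma).
\end{equation}
So the $b$-broadcast on $T$ can be generated from the $B$-broadcast on $T_h$ as follows. Keep each edge of $T$ with probability $\gamma$, and copy the colours on the component of the root. Start a fresh $b$-broadcast below each deleted edge that leaves this component.

The new colours at depth $h$ are a function of the old ones and of independent randomness. Hence $X$ is a conditional expectation of $X_h$, and $\E\varphi(X)\leq\E\varphi(X_h)$ for convex $\varphi$. The function in (a) is convex. For (b), the choice $\varphi(X)=(\max X-1+2\xi)_+/\xi$ gives
\begin{equation}\label{eq:convex}
\Pr(\max X\geq1-\xi)\leq2\Pr(\max X_h\geq1-2\xi).
\end{equation}

Let $X^1,\ldots,X^d$ be the conditional distributions at the children of the root of $T_{h+1}$, each computed from its own subtree. Put
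\[f(c):=\prod_{i=1}^d\big(1+\lambda(qX^i(c)-1)\big),\qquad S:=\frac1q\sum_cf(c),\qquad\mbox{where }\lambda:=\lambda(B).\]
By Bayes' rule, $qX_{h+1}=f/S$. Moreover, $(X^1,\ldots,X^d)$ has density $S\leq2^d$ with respect to the law of $d$ independent copies of $X_h$. Write $\E_0$ for expectation under the latter law.

\medskip\noindent\textbf{Part (a).} Let $Y:=qX_h-1$ and $x_h:=\E Y(c)^2$, which does not depend on $c$. By Parseval's identity, it suffices to show that $x_h$ decays exponentially. We have $\E Y(c)=0$, so $\E_0S=1$ and $\E_0f(c)^2=(1+\lambda^2x_h)^d$. Also
\[\E_0S^2=q^{-2}\sum_{c,c'}\big(1+\lambda^2\,\E[Y(c)Y(c')]\big)^d=1+O(x_h^2),\]
where the linear term vanishes because $\sum_cY(c)=0$.

Now $x_{h+1}=\E_0[(qS)^{-1}\sum_c(f(c)-S)^2]$, and the integrand is at most $(q-1)S$. Split according to whether $S\geq1-\eta$, and use Chebyshev's inequality. This gives
\[x_{h+1}\leq\frac{(1+\lambda^2x_h)^d-1}{1-\eta}+O(x_h^2/\eta^2).\]
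Choose $\eta>0$ with $d\lambda^2<1-\eta$. Non-reconstruction gives $x_h\to0$, so the decay is exponential.

\medskip\noindent\textbf{Part (b).} Here $q\geq3$ and $X_{h+1}(c)\propto\prod_i(1-X^i(c))$. Let $D_h:=1/(1-\max X_h)\in[1,\infty]$, and define $D^i$ from $X^i$ in the same way. Fix a colour that maximises $X_{h+1}$, and let $c_1,c_2$ be two other colours. The sets $I_j:=\{i:X^i(c_j)>1/2\}$ are disjoint, and
\[\frac1{D_{h+1}}\geq X_{h+1}(c_j)\geq\frac1{q2^d}\prod_{i\in I_j}\frac1{D^i}\qquad(j=1,2).\]
Let $\Theta_h:=3^{(3/2)^{h-h_\alpha}}$, with $h_\alpha$ to be chosen. Put $\widetilde D_h:=\min\{D_h,\Theta_h\}$ and $\widetilde D^i:=\min\{D^i,\Theta_h\}$. Since $\Theta_{h+1}=\Theta_h^{3/2}$,
\[\widetilde D_{h+1}\leq q2^d\min_{j=1,2}\prod_{i\in I_j}(\widetilde D^i)^{3/2}\leq q2^d\prod_{i=1}^d(\widetilde D^i)^{3/4}.\]
Write $y_h:=\E\widetilde D_h^\alpha$. The density bound and H\"older's inequality give
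\[y_{h+1}\leq2^d(q2^d)^\alpha\Big(3^\alpha+y_h^{3/4}\Pr(D_h>3)^{1/4}\Big)^d.\]
Let $y_*:=2^d(q2^d)^\alpha(3^\alpha+1)^d$. By non-reconstruction, we can choose $h_\alpha$ so that $\Pr(D_h>3)\leq y_*^{-3}$ for all $h\geq h_\alpha$. Then $y_{h_\alpha}\leq3^\alpha\leq y_*$, and induction gives $y_h\leq y_*$ for all $h\geq h_\alpha$. Markov's inequality and \eqref{eq:convex} finish the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flex}}\label{sec:flex}

\begin{proof}
If $B>0$, every edge is flexible with $\tau=B$ and $\Lambda=\emptyset$. Assume that $B=0$. Apply Lemma~\ref{lem:tree}(b) with $h=r$ and $\xi=n^{-\eta}$. For each fixed $\eta>0$ the resulting probability is $n^{-\omega(1)}$. Letting $\eta\to0$ slowly, we obtain $\xi=n^{-o(1)}$ and $\zeta=n^{-\omega(1)}$ such that $\Pr(\max X\geq1-\xi)\leq\zeta^2$ for all $T$ and $b$. Set $\tau:=\xi^\Delta/q$.

For a point $p$ at a vertex $x$, the \emph{branch} at $p$ is obtained by exploring to depth $r$ from the other points of $x$. Call $\sigma$ \emph{polarised} if some branch is a tree on which the colours at depth $r$ give $\max X\geq1-\xi$. For any pattern $P'$, Lemma~\ref{lem:complete} and a union bound over $p$ give
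\[\E\big[Z_{H_{P'}}\,\mu_{H_{P'}}(\sigma\mbox{ is polarised})\big]\leq n^{O(1)}q^n\zeta^2.\]
Since $b_*\leq w\leq2$, every $O(1)$-good graph has $Z\geq q^nn^{-O(1)}$. By Markov's inequality, the probability that $H_{P'}$ is $O(1)$-good and gives mass more than $\zeta$ to polarised configurations is $n^{-\omega(1)}$.

Now take a union bound over the polynomially many sets of at most $s+1$ pairs of points that could be deleted from $H_P$. It remains to prove that an edge $e$ of a good graph $H$ is flexible whenever $\mu_{H-e}(\sigma\mbox{ is polarised})\leq\zeta$.

Let $U$ be the subgraph of $H$ induced by the ball of radius $r+2$ around an endpoint of $e$. It has at most one cycle. If $e$ is not on a cycle of $U$, then one of its endpoints is not on a cycle of $U$; call that endpoint $u$. Otherwise, let $u$ be either endpoint. Write $e=uv$. In both cases, after discarding $e$ and at most one further edge $uy$, the remaining edges $ux_i$ lead to distinct tree components of $U-u$ that contain neither $v$ nor $y$.

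Let $\Lambda$ consist of $u$ and the vertices at depth less than $r$ below the $x_i$. Let $X^i$ be the conditional distribution at $x_i$ computed in its branch. In $H-e$, given the colours outside $\Lambda$, the probability that $\sigma_u=c$ is proportional to
\[b^{\one\{c=\sigma_y\}}\prod_i\big(1-(1-b)X^i(c)\big)\leq1,\]
where the first factor is absent if there is no $y$. Since $q\geq3$, some colour $c$ differs from both $\sigma_v$ and $\sigma_y$. If $\sigma$ is not polarised, this colour has conditional probability at least $\xi^\Delta/q=\tau$. As $w(c,\sigma_v)\geq1$, the edge is flexible.
\end{proof}

\section{A lower bound on the partition function}\label{sec:Z}

We prove Lemma~\ref{lem:Z} first at the target parameter $B$, and then along the annealing schedule. The first part uses a standard combination of a truncated second moment and small subgraph conditioning; see \cite{CEJKK,CWZ} for closely related arguments. In this section $G=H_\emptyset$.

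\subsection{The target parameter}

Write $Z:=Z_{G,B}$ and $\lambda:=\lambda(B)$. The numbers $N_\ell$ of $\ell$-cycles in $G$ converge to independent Poisson variables with means $\kappa_\ell:=d^\ell/(2\ell)$. We use the following form of small subgraph conditioning, in which $(N)_j$ is a falling factorial.

\begin{lemma}[see {\cite[Section 9.3]{JLR}}]\label{lem:ssc}
Let $\delta_\ell\geq-1$ satisfy $\sum_\ell\kappa_\ell\delta_\ell^2<\infty$, and let $Y=Y(G)\geq0$ have positive mean. Suppose that, for every finitely supported sequence $(j_\ell)$,
\[\frac{\E[Y\prod_\ell(N_\ell)_{j_\ell}]}{\E Y}\to\prod_\ell\big(\kappa_\ell(1+\delta_\ell)\big)^{j_\ell},\qquad\mbox{and that}\qquad\frac{\E Y^2}{(\E Y)^2}\leq\exp\Big(\sum_\ell\kappa_\ell\delta_\ell^2\Big)+o(1).\]
Then $Y/\E Y$ converges in distribution, jointly with the cycle counts. The limit is almost surely positive on the event that there is no cycle of any length $\ell$ with $\delta_\ell=-1$.
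\end{lemma}

\begin{lemma}\label{lem:target}
Conditioned on $G$ being simple, $Z\geq q^n/n$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
\textbf{Step I: moments.} Consider $k\in\{1,2\}$ copies of the model, with spin group $\Gamma=\Z_q^k$, product edge weight $w$, and $\lambda_a=\lambda^{|a|}$ as in \eqref{eq:fourier}. For a distribution $\rho$ on $\Gamma$, put $f_a:=\rho(\chi_a)$ and $|f|^2:=\sum_{a\neq0}|f_a|^2$.

Let $p_N(\rho)$ be the probability that $N$ independent uniform spins have empirical distribution $\rho$. Let $\tilde p_N(\rho)$ be the same probability for the spins of $N/2$ independent pairs, each with law $w/|\Gamma|^2$. A uniform matching of $N$ points whose spins have empirical distribution $\rho$ then has expected weight $\tilde p_N(\rho)/p_N(\rho)$.

Any two spins have a common compatible spin, since $B>0$ or $q\geq3$. So the differences between the possible count vectors of a pair generate all integer vectors with sum zero. In the character basis, the covariance of this count vector is diagonal, with entries $2(1+\lambda_a)>0$ for $a\neq0$. The lattice local limit theorem, applied after an exponential tilt, gives the following uniformly for $|f|\leq\epsilon$, where $\epsilon$ is a small constant:
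\begin{align*}
p_N(\rho)&=c_\Gamma N^{-(|\Gamma|-1)/2}\exp\Big(-\frac N2|f|^2+\mathrm{err}\Big),\\
\tilde p_N(\rho)&=c_\Gamma N^{-(|\Gamma|-1)/2}\prod_{a\neq0}(1+\lambda_a)^{-1/2}\exp\Big(-\frac N2\sum_{a\neq0}\frac{|f_a|^2}{1+\lambda_a}+\mathrm{err}\Big).
\end{align*}
Here $c_\Gamma$ depends only on $\Gamma$, and $\mathrm{err}=O(N|f|^3+|f|)+o(1)$.

Let $Z^{(k)}$ be the total weight of the configurations in $\Gamma^V$ with $|f|\leq\epsilon$. Then
\[\E Z^{(k)}=|\Gamma|^n\sum_{\rho:\,|f|\leq\epsilon}p_n(\rho)\,\frac{\tilde p_{\Delta n}(\rho)}{p_{\Delta n}(\rho)}.\]
The quadratic part of the exponent in this sum is $-\frac n2\sum_{a\neq0}\frac{1-d\lambda_a}{1+\lambda_a}|f_a|^2$. It is negative definite because $d\lambda_a<1$, and it dominates the cubic error when $\epsilon$ is small. Gaussian summation yields
\[\E Z^{(k)}\sim|\Gamma|^n\prod_{a\neq0}(1-d\lambda_a)^{-1/2}.\]
For $k=1$, the configurations with $|f|>\epsilon$ form an exponentially small fraction, so by Lemma~\ref{lem:complete} their contribution is negligible. With $\delta_\ell:=(q-1)\lambda^\ell$, we obtain
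\begin{equation}\label{eq:moments}
\E Z\sim q^n(1-d\lambda)^{-(q-1)/2},\qquad\frac{\E Z^{(2)}}{(\E Z)^2}\to(1-d\lambda^2)^{-(q-1)^2/2}=\exp\Big(\sum_\ell\kappa_\ell\delta_\ell^2\Big).
\end{equation}

\medskip\noindent\textbf{Step II: the planted distribution.} Let $\widehat\Pr$ be the law of $(G,\sigma)$ when $G$ is reweighted by $Z/\E Z$ and $\sigma\sim\mu_G$. Fix a set $E_1$ of $O(1)$ edges, with vertex set $U$, and a colouring $\psi$ of $U$. Prescribing these changes the empirical distributions in Step~I by $O(1/n)$, which does not affect the Gaussian sum. Hence
\begin{equation}\label{eq:planted}
\widehat\Pr(E_1\subseteq G,\ \sigma_U=\psi)=(1+o(1))\Pr(E_1\subseteq G)\,q^{-|U|}\prod_{uv\in E_1}w_B(\psi_u,\psi_v).
\end{equation}
For a union of disjoint cycles, summing over $\psi$ gives a factor $\mathrm{tr}\big((w_B/q)^\ell\big)=1+\delta_\ell$ for each $\ell$-cycle. Unions of overlapping cycles contribute $O(1/n)$ in total. So $Z$ satisfies the first hypothesis of Lemma~\ref{lem:ssc}.

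By \eqref{eq:planted}, the coloured ball of any fixed radius $h$ around a vertex $u$ converges under $\widehat\Pr$ to the broadcast on the $\Delta$-regular tree. In that broadcast, the conditional distribution of the root tends to the uniform distribution as $h\to\infty$, because this holds in each of the $\Delta$ subtrees. For $v$ outside the ball and a nontrivial character $\chi$ of $\Z_q$,
\[\big|\mu_G\big(\chi(\sigma_u)\overline{\chi(\sigma_v)}\big)\big|\leq\mu_G\Big(\big|\mu_G\big(\chi(\sigma_u)\mid\mbox{colours at distance at least $h$ from $u$}\big)\big|\Big).\]
Letting $n\to\infty$ and then $h\to\infty$, the average of the left side over $u,v$ tends to zero in $\widehat\Pr$-mean. For two copies and $a\neq0$, this average, for a suitable $\chi$, bounds $(\mu_G\otimes\mu_G)(|f_a|^2)$. Thus there is $\gamma_n\to0$ for which the event
\[\mathcal A:=\big\{(\mu_G\otimes\mu_G)(|f|>\epsilon)\leq\gamma_n\big\}\]
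has $\widehat\Pr(\mathcal A)\to1$.

\medskip\noindent\textbf{Step III: truncation.} Let $Y:=Z\one_{\mathcal A}$. Then $\E Y\sim\E Z$ and $Y^2\leq Z^{(2)}/(1-\gamma_n)$. The cycle counts have bounded moments under $\widehat\Pr$, so by Cauchy--Schwarz the truncation does not change the limits of their factorial moments. By \eqref{eq:moments}, Lemma~\ref{lem:ssc} applies to $Y$. Finally, $\delta_\ell=-1$ only if $B=0$ and $\ell=1$, and simple graphs have no loops. Since $Z\geq Y$ and $\E Y=\Theta(q^n)$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:Z}}

\begin{proof}
Fix $b\in[B,1]$, and put $z:=q^nn^{-C_0}$. Obtain $G'$ from $G$ by keeping each edge independently with probability $\lambda(b)/\lambda(B)$. By \eqref{eq:perc}, $Z_{G,b}=\E[Z_{G',B}\mid G]$. So if $Z_{G,b}<z$, then $Z_{G',B}<2z$ with conditional probability at least $1/2$. Given $G'$, the other edges of $G$ form a uniform matching. Lemma~\ref{lem:complete} therefore gives
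\[\E\big[Z_{G,B}\one\{Z_{G,b}<z\}\big]\leq2\,\E\big[Z_{G,B}\one\{Z_{G',B}<2z\}\big]\leq4z(\Delta n+1)^q.\]
By Markov's inequality,
\[\Pr\big(Z_{G,B}\geq q^n/n\mbox{ and }Z_{G,b}<z\big)=O(n^{q+1-C_0})=O(n^{-M-6}).\]
A union bound over $b_0,\ldots,b_J$, together with Lemma~\ref{lem:target}, completes the proof.
\end{proof}

\end{document}
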